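\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Tunneling between the corners of a magnetic polygon}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The lowest states of the Neumann magnetic Laplacian on a polygon sit in the corners and communicate through edge waves of complex momentum. For convex equiangular polygons with at least four sides we determine the resulting exponentially small eigenvalue splitting at large fields: its rate, its amplitude and its flux-dependent phase. As an application, the square has the largest ground state energy among all rectangles of given area once the flux is large.
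\end{abstract}

\section{Introduction}

Under Neumann boundary conditions, a charged particle in a strong homogeneous field $B$ lowers its energy by moving to the boundary, and lowers it further in a convex corner. If a polygon has several equal corners, the particle tunnels between them and the corner level splits. Bonnaillie-No\"el and Dauge \cite{BD} bounded the splitting from above by $O(e^{-C\sqrt B})$. Computations for the square \cite{BDMV} show four eigenvalues winding around one another like a braid. Finding the asymptotic law behind this picture has remained an open problem; to our knowledge not even a lower bound on the effect is known. Tunneling formulas exist for smooth symmetric domains \cite{BHR,HKS}, where the energy approaches the bottom of the edge band, and for corners without a magnetic field \cite{HP}.

We obtain the law by treating a corner as Buchendorfer and Graf \cite{BG} treat a bend. In a gauge with no component along the boundary, the straight parts are described by the Fourier fibers of the half-plane Hamiltonian, and the bend only supplies the coefficients which connect incoming and outgoing edge waves. Their waves propagate. Ours lie a fixed distance below the edge band and have complex momenta. The new points are that a corner state necessarily emits such a wave, and that a single wave governs the tunneling.

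Some notation is needed to state the results. By scaling we work at unit field: the eigenvalues of a domain $\Omega$ in the field $B$ are $B$ times those of $\sqrt B\,\Omega$ in the field $1$. We identify $\R^2$ with $\C$ and set
\[
A(x)=\tfrac12(-x_2,x_1),\qquad \nabla_A=\nabla-iA,\qquad q_\Omega(\psi)=\int_\Omega|\nabla_A\psi|^2 .
\]
The form $q_\Omega$ is defined on $H^1_A(\Omega)=\{\psi\in L^2:\nabla_A\psi\in L^2\}$. Its operator is $H_\Omega$, with eigenvalues $\lambda_1(\Omega)\le\lambda_2(\Omega)\le\dots$ if $\Omega$ is a polygon.

The model for a side is the half-plane $\Omega_0=\{s+it:t>0\}$. Multiplication by $e^{-ist/2}$ leads to the Landau gauge, in which $\nabla_A=(\partial_s+it,\partial_t)$. The Fourier transform in $s$ then gives the fibers
\[
h(k)=-\partial_t^2+(k+t)^2\quad\text{on }L^2(\R_+),
\]
with a Neumann condition at $t=0$. The number $\Theta_0=\min_{k\in\R}\inf\operatorname{spec}h(k)\approx0.59$ is attained only at $k_0=-\sqrt{\Theta_0}$ \cite{DH}.

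The model for a corner is the sector $S=\{0<\arg x<\alpha\}$, where we assume
\[
\pi/2\le\alpha<\pi .
\]
The essential spectrum of $H_S$ is $[\Theta_0,\infty)$ \cite{Bo}, and $\mu=\inf\operatorname{spec}H_S$ satisfies $0<\mu<\Theta_0$ \cite{Bo,KS}. Let $E$ be the ground state space and $d=\dim E<\infty$. Along the outgoing and the incoming edge we write a state $u$ in the Landau gauge:
\[
u^+(s,t)=e^{-ist/2}u(s+it)\quad(s>0),\qquad
u^-(s,t)=e^{-ist/2}u\bigl(-e^{i\alpha}(s+it)\bigr)\quad(s<0).
\]
The map $u\mapsto\overline{u(e^{i\alpha}\bar x)}$ is an antiunitary involution commuting with $H_S$. We fix an orthonormal basis $u_1,\dots,u_d$ of $E$ consisting of fixed vectors, so that
\begin{equation}\label{refl}
u_a^-(s,t)=\overline{u_a^+(-s,t)} .
\end{equation}

Let $f(z)=D_{(\mu-1)/2}(\sqrt2z)$ be the entire solution of $-f''+z^2f=\mu f$ which decays as $z\to+\infty$. The decaying edge waves of energy $\mu$ are
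\[
e^{iks}F_k(t),\qquad F_k(t)=\frac{f(k+t)}{f(k)},\qquad k\in Z:=\{k:\Im k>0,\ f'(k)=0\}.
\]
By Lemma~\ref{fiber} below, the heights $\Im k$ of the points of $Z$ are distinct and have no finite accumulation point. Our first result describes a corner state far from the corner.

\begin{theorem}\label{tail}
There are linear functionals $v_k$ on $E$, $(k\in Z)$, such that for $u\in E$ and every $Y>0$ which is not one of the heights,
\begin{equation}\label{exp}
e^{Ys}\Bigl(u^+-\sum_{k\in Z,\ \Im k<Y}v_k(u)e^{iks}F_k(t)\Bigr)\in H^1_A(\{s>2,\,t>0\}).
\end{equation}
If $u\neq0$, then $v_k(u)\ne0$ for some $k$.
\end{theorem}

Hence there is a unique lowest point
\[
k_*=\xi+i\gamma\in Z
\]
with $v_{k_*}\neq0$. We define a column vector $c\in\C^d\setminus\{0\}$ by
\begin{equation}\label{cdef}
c_a=\bigl(i(k_*^2-\mu)\bigr)^{1/2}\,v_{k_*}(u_a).
\end{equation}
The data $k_*$ and $c$ depend only on the angle.

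\begin{remark}
We have $\gamma^2>\Theta_0-\mu$, so the decay is always faster than an Agmon estimate predicts. Indeed, $F=F_{k_*}$ satisfies $\langle F,h(\xi)F\rangle=(\mu+\gamma^2)\|F\|^2$ and is not an eigenfunction of $h(\xi)$.
\end{remark}

Now let $\Omega$ be a convex $n$-gon, $n\ge4$, all of whose angles equal $\alpha=\pi-2\pi/n$. Its vertices $z_j$, $(j\in\Z_n)$, are numbered counterclockwise. Put
\[
\ell_j=|z_{j+1}-z_j|,\qquad \ell=\min_j\ell_j,\qquad \varphi_j=\tfrac12 z_j\wedge z_{j+1},
\]
so that $\sum_j\varphi_j=|\Omega|$ is the flux. With $e_j$ the standard basis of $\C^n$, define on $\C^n\otimes\C^d$
\begin{equation}\label{M}
M=-\sum_{j\in\Z_n}\Bigl(e^{i(\varphi_j+k_*\ell_j)}\,e_{j+1}e_j^T\otimes cc^T+\text{adjoint}\Bigr).
\end{equation}

\begin{theorem}\label{main}
There are $C,\delta>0$, depending only on $n$, such that for all large $\ell$
\[
|\lambda_p(\Omega)-\mu-m_p|\le Ce^{-(\gamma+\delta)\ell},\qquad(p=1,\dots,nd),
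\]
where $m_1\le\dots\le m_{nd}$ are the eigenvalues of $M$. The other eigenvalues of $H_\Omega$ stay a fixed distance above $\mu$. The error is smaller than the effect:
\begin{equation}\label{two}
|c|^2e^{-\gamma\ell}\le -m_1\le2|c|^2e^{-\gamma\ell}.
\end{equation}
\end{theorem}

For regular polygons $M$ can be diagonalized. Write $c^Tc=\varrho|c|^2e^{i\omega}$ with $0\le\varrho\le1$; if $d=1$, then $\varrho=1$.

\begin{corollary}\label{reg}
Let $\Omega$ be a regular $n$-gon of side $L$, $n\ge 4$, centered at $0$. In the field $B$, the lowest eigenvalue with angular momentum $m$ modulo $n$ is
\begin{gather*}
\lambda^{(m)}(B)=B\mu-B|c|^2e^{-\gamma L\sqrt B}\Bigl(\mathcal E(\vartheta_m)+O\bigl(e^{-\delta L\sqrt B}\bigr)\Bigr),\qquad(B\to\infty),\\
\vartheta_m=\frac{B|\Omega|-2\pi m}{n}+\xi L\sqrt B+\omega,\qquad
\mathcal E(\vartheta)=\begin{cases}2\cos\vartheta,&d=1,\\ \varrho\cos\vartheta+\sqrt{1-\varrho^2\sin^2\vartheta},&d\ge2.\end{cases}
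\end{gather*}
If $\varrho>0$, in particular if $d=1$, the ground state runs through all $n$ symmetry classes infinitely often, and it is degenerate along a sequence $B\to\infty$.
\end{corollary}

\begin{proposition}\label{flat}
If $\alpha$ is close enough to $\pi$, in particular for all large $n$, then $d=1$ and $k_*$ is the lowest point of $Z$.
\end{proposition}

\begin{remark}
We expect the same for all $n\geq4$, but do not prove it. For small $n$, including the square, the asymptotic formulas above are unconditional, while the assertion about crossings retains the hypothesis $\varrho>0$.
\end{remark}

We next turn to shape optimization. Fournais and Helffer \cite{FH} conjectured that the disk maximizes $\lambda_1$ among simply connected domains of given area. Vu \cite{Vu} proved the analogous statement for rectangles at weak fields. At strong fields, rectangles of fixed shapes have the same expansion of $\lambda_1$ to all orders in $B^{-1/2}$, and tunneling decides the question.

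\begin{theorem}\label{rect}
There is $\Phi_0$ with the following property. Among all rectangles $\Omega$ of a given area with $B|\Omega|\ge\Phi_0$, the square, and only the square, maximizes the lowest Neumann eigenvalue in the field $B$.
\end{theorem}

No bound on the aspect ratio and no assumption on $d$ is made here.

Section~\ref{heur} explains the form of \eqref{M} informally and is not used later. Theorem~\ref{tail} is proved in Section~\ref{sec:tail}, Theorems~\ref{main} and \ref{rect} in Section~\ref{sec:mat}, and Proposition~\ref{flat} in Section~\ref{sec:flat}. Three technical lemmas are proved in the Appendix.

\section{Evanescent edge waves and the tunneling phase}\label{heur}

Near its minimum the lowest edge band has the form $\Theta_0+D(k-k_0)^2$. If a corner binds weakly, it acts on the edge motion like an attractive point interaction. Its state is then $\sqrt\gamma\,e^{ik_0s-\gamma|s|}$ with $D\gamma^2=\Theta_0-\mu$. Two such states at distance $\ell$ are coupled by the amplitude $-2D\gamma^2e^{i(k_0+i\gamma)\ell}$. This is the Wronskian of the two states, taken anywhere between the corners.

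For a corner of finite strength the parabola must be replaced by the exact band, continued to complex $k$. The momentum becomes a zero of $f'$, and the Wronskian becomes the current through a line perpendicular to the side.

On a closed boundary the tangential component of $A$ cannot be gauged away globally, and the defect is the flux. A wave going once around a regular polygon thus collects the phase
\[
|\Omega|+n\xi\ell+n\omega .
\]
The three terms come from the flux, the sides and the corners. The angle $\omega$ plays the role of the scattering phase of a bend in \cite{BG}. The energy is lowest when the total phase lies in $2\pi\Z$, and the optimal angular momentum changes about once per flux quantum.

This reasoning presupposes that the corner emits an edge wave at all. That is not obvious, since solutions in a magnetic field may decay like Gaussians.

\section{Corner states along an edge}\label{sec:tail}

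The fibers $h(k)$, $(k\in\C)$, form an entire family with compact resolvents. The operator $h(k)-\mu$ fails to be invertible exactly when $f'(k)=0$, and its kernel is then spanned by $F_k$. We write $\tilde h(k)$ for the same differential operator on $L^2(\R)$. If $|\Im k|\le Y$ and $\mu<1$, taking a real part gives, for both operators,
\begin{equation}\label{apr}
\|\phi'\|^2+\|(\Re k+t)\phi\|^2\le\|(h(k)-\mu)\phi\|\,\|\phi\|+(Y^2+1)\|\phi\|^2 .
\end{equation}

We use the classical asymptotics of $f$ as $z\to\infty$ \cite[\S12.9]{DLMF}. For $0<\mu<1$ and small $\eta>0$,
\begin{equation}\label{pcf}
\begin{aligned}
f(z)&\sim C_1z^{\frac{\mu-1}2}e^{-z^2/2},&&(|\arg z|\le\tfrac{3\pi}4-\eta),\\
f(z)&\sim C_1z^{\frac{\mu-1}2}e^{-z^2/2}+C_2z^{-\frac{\mu+1}2}e^{z^2/2},&&(\tfrac\pi4+\eta\le\arg z\le\tfrac{5\pi}4-\eta),
\end{aligned}
\end{equation}
with $C_1,C_2\ne0$. These relations may be differentiated, and $f(\bar z)=\overline{f(z)}$.

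\begin{lemma}\label{fiber}
\begin{enumerate}
\item Let $0<\mu<1$ and $Y>0$. On the strip $|\Im k|\le Y$ the resolvent $(\tilde h(k)-\mu)^{-1}$ exists and is bounded. So is $(h(k)-\mu)^{-1}$ outside a compact subset of the strip. Both statements are locally uniform in $\mu$.
\item Let $0<\mu<\Theta_0$. Then $f'$ has no real zero, and at most one zero on each horizontal line. The poles of $(h(k)-\mu)^{-1}$ are simple, and at each of them
\begin{equation}\label{cur}
\int_0^\infty2(k+t)F_k(t)^2\dd t=\mu-k^2\ne0 .
\end{equation}
\end{enumerate}
\end{lemma}

The expansion \eqref{exp} follows by the residue method of \cite{AN}. The main point of the next proof is its second half.

\begin{proof} (Theorem~\ref{tail})
Since $\alpha\ge\pi/2$, the quadrant $\{s,t>0\}$ lies in $S$. Let $\chi(s)$ be smooth, $0$ for $s\le1$ and $1$ for $s\ge2$. Then $w=\chi u^+$, extended by zero, lies in the domain of the half-plane operator, and
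\[
g:=(H_{\Omega_0}-\mu)w=-\chi''u^+-2\chi'(\partial_s+it)u^+
\]
is square integrable and supported in $1\le s\le2$. Its transform $\hat g(k)=\int e^{-iks}g\dd s$ is entire with values in $L^2(\R_+)$, and $\|\hat g(k)\|\le Ce^{2|k|}$. It is square integrable on horizontal lines, and it tends to $0$ as $|\Re k|\to\infty$, uniformly in strips. For real $k$,
\[
\hat w(k)=(h(k)-\mu)^{-1}\hat g(k).
\]
By Lemma~\ref{fiber} we may move the contour of the inverse transform to $\Im k=Y$. The poles crossed are simple, with residues in the kernel of $h(k)-\mu$, and they produce the sum in \eqref{exp}. The remainder, multiplied by $e^{Ys}$, has the transform $\hat w(\cdot+iY)$. It lies in $H^1_A$ by \eqref{apr} and Plancherel's theorem.

Suppose now that all $v_k(u)$ vanish. Then the trace $b(s)=w(s,0)$ is supported in $s\ge1$ and satisfies $e^{Ys}b\in L^2$ for all $Y$. Hence $\hat b$ is entire, and bounded for $\Im k\le0$. Multiplying the equation for $\hat w$ by $f(k+t)$ and integrating gives
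\begin{equation}\label{quot}
-f'(k)\,\hat b(k)=\int_0^\infty f(k+t)\,\hat g(k,t)\dd t .
\end{equation}
By \eqref{pcf},
\[
|f(z)|\le C\bigl(e^{-\Re z^2/2}+\mathbf 1_{\{\Re z<0\}}\,e^{\Re z^2/2}\bigr),\qquad(z\in\C).
\]
So $f'$ and the right side of \eqref{quot} have order at most $2$, and the same follows for their entire quotient $\hat b$.

Consider $k=x+iy$ on the two rays $\arg k=5\pi/12$ and $\arg k=7\pi/8$. On both, \eqref{pcf} gives $|f'(k)|\ge C^{-1}e^{|x^2-y^2|/2}$ for large $|k|$. On the first ray $0<x<y$, so that
\[
|f(k+t)|\le Ce^{(y^2-x^2)/2}e^{-t^2/2}.
\]
On the second $x<0$ and $y^2\le x^2-y^2$, so that
\[
\|f(k+\cdot)\|\le C\bigl(e^{y^2/2}+|x|^{1/2}e^{(x^2-y^2)/2}\bigr)\le C(1+|x|)^{1/2}e^{(x^2-y^2)/2}.
\]
By \eqref{quot}, $|\hat b(k)|\le Ce^{3|k|}$ on both rays. They divide the upper half-plane into the angles $5\pi/12$, $11\pi/24$ and $\pi/8$, all less than $\pi/2$. By the Phragm\'en--Lindel\"of theorem $\hat b$ has exponential type, and by the Paley--Wiener theorem $b$ has compact support. Thus $u$ has vanishing Cauchy data on a half-line of $\partial S$. Holmgren's theorem and the analyticity of $u$ in $S$ give $u=0$.
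\end{proof}

The bulk offers no slower decay than the edges:

\begin{lemma}\label{decay}
For $u\in E$ and $y<\gamma$, both $e^{y|x|}u$ and $e^{y|x|}\nabla_Au$ lie in $L^2(S)$.
\end{lemma}

\begin{proof}
Within distance $2$ of $\partial S$ this follows from \eqref{exp} and \eqref{refl}. Let $\eta$ be a cutoff with bounded derivatives, equal to $0$ within distance $1$ of $\partial S$ and to $1$ beyond distance $2$. Then $g=(H_{\R^2}-\mu)(\eta u)$ satisfies $e^{y|x|}g\in L^2$ for all $y<\gamma$. Given a unit vector $e$, pass to a Landau gauge with $s=e\cdot x$. The transform of $\eta u$ is $(\tilde h(k)-\mu)^{-1}\hat g(k)$. By Lemma~\ref{fiber} and \eqref{apr} it continues to $|\Im k|<\gamma$, and $e^{y\,e\cdot x}\eta u\in H^1_A$ for $0<y<\gamma$. Finitely many directions $e$ suffice for any given $y<\gamma$.
\end{proof}

\section{The interaction matrix at large magnetic fields}\label{sec:mat}

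We place the corner states at the vertices by magnetic translations. Let $R_j$ be the rotation taking the positive real axis to the direction of $z_{j+1}-z_j$. Then $S_j=z_j+R_jS$ contains $\Omega$, and
\[
\psi_{j,a}(x)=e^{\frac i2z_j\wedge x}\,u_a\bigl(R_j^{-1}(x-z_j)\bigr)
\]
is a ground state of $H_{S_j}$. We use the same symbol for its restriction to $\Omega$. Choose $g_0>0$ with $H_S\ge\mu+g_0$ on $E^\perp$; then $\mu+g_0\le\Theta_0$. Let $P$ be the spectral projection of $H=H_\Omega$ for $(-\infty,\mu+g_0/2]$.

\begin{lemma}\label{count}
The sets $\Omega$ and $S_j$ agree within distance $\ell$ of $z_j$, and non-adjacent vertices are at distance at least $\sqrt2\,\ell$. For large $\ell$ we have $\lambda_{nd+1}(\Omega)\ge\mu+3g_0/4$.
\end{lemma}

We follow the interaction matrix scheme of \cite{HS}. Let $G$ be the Gram matrix of the vectors $P\psi_{j,a}$, and let $W$ be the matrix with entries $\langle P\psi_{j',a'},(H-\mu)P\psi_{j,a}\rangle$. Inner products are linear in the second argument.

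\begin{proposition}\label{mat}
For large $\ell$ the $P\psi_{j,a}$ form a basis of $\operatorname{Ran}P$, and $G\to1$ as $\ell\to\infty$. The matrix $\mathcal H=G^{-1/2}WG^{-1/2}$, which represents $H-\mu$ in the orthonormalized basis, satisfies
\[
\|\mathcal H-M\|\le Ce^{-(\gamma+\delta)\ell}.
\]
\end{proposition}

We first draw the consequences and prove the proposition afterwards.

\begin{proof} (Theorem~\ref{main} and Corollary~\ref{reg})
The eigenvalue estimate follows from the proposition and Lemma~\ref{count} by the min-max principle. The compression of $M$ to the two ends of a shortest side has the eigenvalue $-|c|^2e^{-\gamma\ell}$. The sum in \eqref{M} without the adjoints has norm $|c|^2e^{-\gamma\ell}$. This gives \eqref{two}.

For a regular polygon centered at $0$ we have $\varphi_j=|\Omega|/n$, and the rotation by $2\pi/n$ permutes the $\psi_{j,a}$ cyclically. So $\mathcal H$ and $M$ split according to the angular momentum $m$, which corresponds to the vector $\sum_je^{2\pi imj/n}e_j$. The block of $M$ is
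\[
-e^{-\gamma\ell}\,2\Re\bigl(e^{i(\vartheta_m-\omega)}cc^T\bigr).
\]
For $d=1$ this is the claim. In general, write $e^{i(\vartheta_m-\omega)/2}c=p+ip'$ with $p,p'$ real. The matrix $2(pp^T-p'p'^T)$ has rank at most two. On a plane containing $p$ and $p'$ its trace is $2\varrho|c|^2\cos\vartheta_m$ and its determinant is $-|c|^4(1-\varrho^2)$. Its largest eigenvalue is therefore $|c|^2\mathcal E(\vartheta_m)$. Undoing the scaling gives the formula.

If $\varrho>0$, then $\mathcal E$ has a strict maximum at $0$ modulo $2\pi$. So class $m$ alone contains the ground state whenever $B$ is large and $\vartheta_m\in2\pi\Z$. This happens infinitely often for each $m$, and the continuous functions $\lambda^{(m)}$ must cross in between.
\end{proof}

\begin{proof} (Proposition~\ref{mat})
Put $r=2\ell/3$, $y=7\gamma/8$ and $\eps=e^{-yr}$, so that $\eps^2=e^{-7\gamma\ell/6}$. Let $\chi_j$ be a function of $|x-z_j|$, equal to $1$ up to $r-1$ and to $0$ from $r$ on, with derivatives bounded independently of $\ell$. The functions $\phi_{j,a}=\chi_j\psi_{j,a}$ lie in the domain of $H$, because a radial cutoff preserves the Neumann condition. By Lemma~\ref{decay},
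\[
\|(H-\mu)\phi_{j,a}\|+\|\phi_{j,a}-\psi_{j,a}\|=O(\eps),\qquad\text{hence}\quad\|(1-P)\phi_{j,a}\|=O(\eps).
\]
The Gram matrix of the $\phi_{j,a}$ is $1+O(\eps)$. With Lemma~\ref{count} this shows that the $P\phi_{j,a}$ form a basis of $\operatorname{Ran}P$. The $P\psi_{j,a}$ arise from it by a matrix $1+O(\eps)$. Inserting $P$ changes $\langle\phi_{j',a'},(H-\mu)\phi_{j,a}\rangle$ by $O(\eps^2)$. Since $\|M\|=O(e^{-\gamma\ell})$, it suffices to compare these inner products with the entries of $M$.

For $j'=j$ they are $O(\eps^2)$, because $(H-\mu)\phi_{j,a}$ is supported in $|x-z_j|\ge r-1$. For non-adjacent vertices they vanish, because $2r<\sqrt2\,\ell$. It remains to consider $\phi=\phi_{j,b}$ and $\tilde\phi=\phi_{j+1,a}$.

Use the coordinates $x=z_j+R_j(s+it)$. Let $\theta(s)$ be a smooth step of fixed profile, equal to $1$ for $s\le\ell_j/2-1$ and to $0$ for $s\ge\ell_j/2+1$. The product rule in the form $q_\Omega$ gives
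\begin{multline}\label{green}
\langle\tilde\phi,(H-\mu)\phi\rangle=\langle\theta\tilde\phi,(H-\mu)\phi\rangle+\langle(H-\mu)\tilde\phi,(1-\theta)\phi\rangle\\
-\int_\Omega\nabla\theta\cdot\bigl(\overline{\tilde\phi}\,\nabla_A\phi-\overline{\nabla_A\tilde\phi}\;\phi\bigr).
\end{multline}
On the support of $\theta$ we have $|x-z_{j+1}|\ge|x-z_j|-2$. In the first term both distances are thus at least $r-3$, and it is $O(\eps^2)$. The second term is bounded in the same way.

On the half-strip $\{|s-\ell_j/2|\le1,\ t>0\}$, which lies in $S_j\cap S_{j+1}$, the two distances differ by at most $2$. At a further cost $O(\eps^2)$ we may therefore drop $\chi_j,\chi_{j+1}$ in the third term and integrate over the whole half-strip. There both states can be written in one Landau gauge. With $\Gamma=\exp\frac i2(z_j\wedge x+st)$,
\[
\psi_{j,b}=\Gamma\,u_b^+(s,t),\qquad \psi_{j+1,a}=\Gamma\,e^{-i\varphi_j}\,u_a^-(s-\ell_j,t),
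\]
because $\frac12(z_{j+1}-z_j)\wedge x-\frac12\ell_jt=-\varphi_j$.

Choose $Y>\gamma$ below the next height in $Z$, and abbreviate $F=F_{k_*}$, $v_a=v_{k_*}(u_a)$. By \eqref{exp} and \eqref{refl},
\[
u_b^+(s,t)=v_be^{ik_*s}F(t)+\dots,\qquad\overline{u_a^-(s-\ell_j,t)}=v_ae^{ik_*(\ell_j-s)}F(t)+\dots,
\]
with remainders of size $O(e^{-Y\ell_j/2})$ in the $H^1_A$-norm of the half-strip. Since $\int\theta'\dd s=-1$, the third term in \eqref{green} becomes
\[
v_av_b\,e^{i(\varphi_j+k_*\ell_j)}\int_0^\infty2i(k_*+t)F(t)^2\dd t+O\bigl(\eps^2+e^{-(\gamma+Y)\ell/2}\bigr).
\]
By \eqref{cur} and \eqref{cdef} the main term is $-c_ac_be^{i(\varphi_j+k_*\ell_j)}$. This proves the proposition with $\delta=\min\{\gamma/6,(Y-\gamma)/2\}$.
\end{proof}

We now specialize to rectangles centered at $0$, with sides
\[
\ell_0=\ell_2=Le^{-\epsilon/L},\qquad\ell_1=\ell_3=Le^{\epsilon/L},
\]
the side $\ell_0$ being horizontal. Write $\lambda(\ell_0,\ell_1)$ for the lowest eigenvalue. For very small $\epsilon$ the error in Theorem~\ref{main} exceeds the difference between rectangle and square. The following lemma will allow us to differentiate that error.

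\begin{lemma}\label{anal}
Fix $X>0$. For large $L$ the matrix $\mathcal H$ extends analytically in $\epsilon$ to $|\epsilon|\le4X$, with a bound independent of $L$.
\end{lemma}

\begin{proof} (Theorem~\ref{rect})
We must show that $\lambda(\ell_0,\ell_1)<\lambda(L,L)$ for all $\epsilon>0$, once $L$ is large. By Theorem~\ref{main} there is $\ell_*$ such that
\begin{equation}\label{crude}
\tfrac12|c|^2e^{-\gamma a}\le\mu-\lambda(a,b)\le3|c|^2e^{-\gamma a},\qquad(b\ge a\ge\ell_*).
\end{equation}
Put $X=\gamma^{-1}\log7$. There are three cases.

1. Let $\ell_0<\ell_*$. Choose an integer $p$ with $\ell_*\le p\ell_0\le2\ell_*$. Cutting a rectangle into $p$ congruent strips can only lower the Neumann ground state energy. So for $L\ge2\ell_*$,
\[
\lambda(\ell_0,\ell_1)\le\lambda(p\ell_0,\ell_1)\le\mu-\tfrac12|c|^2e^{-2\gamma\ell_*}.
\]
This is less than $\lambda(L,L)$ for large $L$.

2. Let $\ell_*\le\ell_0\le L-X$. The claim follows directly from \eqref{crude}.

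3. Let $\ell_0>L-X$, so that $0<\epsilon\le2X$ for large $L$. Conjugate $\mathcal H$ and $M$ by $\operatorname{diag}(1,e^{i\eta},1,e^{i\eta})\otimes1$, where $\eta=\xi(\ell_0-\ell_1)/2$, and call the results $\mathcal H(\epsilon)$ and $M(\epsilon)$. This distributes the phases equally over the four sides:
\begin{gather*}
M(\epsilon)=-\sum_je^{-\gamma\ell_j}\bigl(e^{i\vartheta}e_{j+1}e_j^T\otimes cc^T+e^{-i\vartheta}e_je_{j+1}^T\otimes\bar c\,\bar c^T\bigr),\\
\vartheta=L^2/4+\xi L\cosh(\epsilon/L).
\end{gather*}
Since $\ell_{0}=L-\epsilon+O(\epsilon^2/L)$, $\ell_{1}=L+\epsilon+O(\epsilon^2/L)$ and $\vartheta(\epsilon)=\vartheta(0)+O(\epsilon^2/L)$,
\begin{equation}\label{cosh}
\tfrac12\bigl(M(\epsilon)+M(-\epsilon)\bigr)=\cosh(\gamma\epsilon)\,M(0)+O\bigl(\epsilon^2L^{-1}e^{-\gamma L}\bigr).
\end{equation}

By Lemma~\ref{anal}, $\mathcal R=\mathcal H-M$ is analytic and bounded on $|\epsilon|\le4X$, uniformly in $L$. By Proposition~\ref{mat} it is $O(e^{-(\gamma+\delta)L})$ on the real diameter. The two-constants theorem, applied in both half-disks, gives $\mathcal R=O(e^{-(\gamma+\delta/2)L})$ on a complex neighborhood of $[-2X,2X]$ which does not depend on $L$. By Cauchy's estimate $\mathcal R''$ obeys the same bound on that interval.

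Let $w$ be a normalized lowest eigenvector of $\mathcal H(0)$. By \eqref{crude}, $\langle w,M(0)w\rangle\le-\frac14|c|^2e^{-\gamma L}$ for large $L$. The rectangles for $\pm\epsilon$ are congruent, so \eqref{cosh} yields
\begin{align*}
\lambda(\ell_0,\ell_1)-\lambda(L,L)&\le\bigl\langle w,\bigl[\tfrac12\mathcal H(\epsilon)+\tfrac12\mathcal H(-\epsilon)-\mathcal H(0)\bigr]w\bigr\rangle\\
&\le-\epsilon^2e^{-\gamma L}\bigl(\tfrac18\gamma^2|c|^2-CL^{-1}-Ce^{-\delta L/2}\bigr).
\end{align*}
The right side is negative for large $L$.
\end{proof}

\section{Nearly flat corners and remaining questions}\label{sec:flat}

For a nearly flat corner we identify $k_*$ by comparison with the half-plane in an exponentially weighted space.

\begin{proof} (Proposition~\ref{flat})
We rescale the angle as in \cite{Bo}. In polar coordinates, the map
\[
T(r,\vartheta)=\bigl(r\sqrt{\alpha/\pi},\,\pi\vartheta/\alpha\bigr)
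\]
sends $S$ onto $\Omega_0$. It preserves the area and the one-form $A=\frac12r^2\mathrm d\vartheta$. It turns $q_S$ into the form $q^\alpha$ in which the radial part of $q_{\Omega_0}$ is multiplied by $\alpha/\pi$ and the angular part by $\pi/\alpha$. In particular $\alpha\Theta_0/\pi\le\mu<\Theta_0$.

At the energy $\Theta_0$, the only real zero of $f'$ is $k_0$. It is double, since $f''(k_0)=(k_0^2-\Theta_0)f(k_0)=0$ and $f'''(k_0)=2k_0f(k_0)\ne0$. Fix $y>0$ so that there is no other zero in $|\Im k|\le y$. By Lemma~\ref{fiber} and Hurwitz's theorem, for $\alpha$ near $\pi$ this strip contains exactly two zeros $k_1,\bar k_1$ at the energy $\mu$, with $0<\Im k_1<y$. It suffices to show that $v_{k_1}$ is injective on $E$.

Let $v_{k_1}(u)=0$. On $S$ we have $s\circ T\le\max\{x_1,0\}$. By \eqref{exp}, the function $w=e^{ys}\,u\circ T^{-1}$ therefore lies in $H^1_A(\Omega_0)$. Consider the bounded sesquilinear form on $H^1_A(\Omega_0)$ defined by
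\[
Q_\alpha(\phi,w)=q^\alpha(e^{ys}\phi,e^{-ys}w)-\mu\langle\phi,w\rangle ,
\]
where the exponentials cancel in the integrand. The eigenvalue equation says that $Q_\alpha(\cdot,w)=0$.

Let $Q_\pi$ be the corresponding form for $\alpha=\pi$ and $\mu=\Theta_0$. Its operator has the fibers $h(k+iy)-\Theta_0$, $(k\in\R)$, so it is boundedly invertible on $L^2$ by Lemma~\ref{fiber}. As $Q_\pi$ becomes coercive after adding a constant, it defines an isomorphism from $H^1_A$ onto its dual. Since $Q_\alpha-Q_\pi=O(\pi-\alpha)$ in norm, so does $Q_\alpha$ for $\alpha$ near $\pi$. Hence $w=0$.
\end{proof}

Two questions are left open. The first is whether $v_{k_1}$, with $k_1$ the lowest point of $Z$, is injective for all $\alpha\in[\pi/2,\pi)$. This would extend Proposition~\ref{flat} to every $n\ge4$. The second concerns the equilateral triangle. An acute sector contains no quadrant, and our proof of Theorem~\ref{tail} does not apply to it.

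\section{Appendix}

\subsection{The fibers at complex momentum}

\begin{proof} (Lemma~\ref{fiber})
1. A square integrable solution of $(\tilde h(k)-\mu)\phi=0$ is a multiple of $f(k+t)$. By \eqref{pcf} this function grows as $t\to-\infty$. So $\tilde h(k)-\mu$ is invertible. The norm of the inverse is continuous in $(k,\mu)$ and, by translation invariance, independent of $\Re k$. It is thus bounded on strips.

Let $g=(h(k)-\mu)\phi$ and $x=\Re k$. For large positive $x$, \eqref{apr} gives $\|\phi\|\le C\|g\|$. For large negative $x$, take a cutoff $\zeta(t)=\zeta_0(t/|x|)$ equal to $0$ for $t\le|x|/4$ and to $1$ for $t\ge|x|/2$. Then
\[
\|(1-\zeta)\phi\|\le\frac2{|x|}\|(x+t)\phi\|,\qquad
\|\zeta\phi\|\le C\|g\|+\frac C{|x|}\bigl(\|\phi\|+\|\phi'\|\bigr),
\]
the latter by the bound for $\tilde h(k)$. With \eqref{apr} we again get $\|\phi\|\le C\|g\|$. Injectivity implies invertibility because $h(k)$ has compact resolvent.

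2. A real zero would make $\mu<\Theta_0$ an eigenvalue of $h(k)$. For $y>0$ we use the Green transform $I(x)=\Im(\bar ff')(x+iy)$, as in \cite{Hi}. It satisfies $I'(x)=2xy|f|^2$ and $I(+\infty)=0$. So $I<0$ on $[0,\infty)$, and $I$ is strictly decreasing on $(-\infty,0]$. Hence $I$, and with it $f'$, vanishes at most once on the line. The case $y<0$ follows by conjugation.

Identity \eqref{cur} is obtained by integrating $\bigl((z^2-\mu)f^2-f'^2\bigr)'=2zf^2$. Its right side is nonzero because $k$ is not real. A pole of higher order would give a solution $\phi_1$ of $(h(k)-\mu)\phi_1+2(k+t)F_k=0$ in the domain of $h(k)$. Multiplying by $F_k$ and integrating would contradict \eqref{cur}.
\end{proof}

\subsection{Localization at the corners}

\begin{proof} (Lemma~\ref{count})
The numbers $\ell_j-\ell$ are the side lengths of a possibly degenerate convex polygon with the same side directions. So $\overline\Omega$ is the Minkowski sum of that polygon and a regular $n$-gon of side $\ell$. It therefore contains a translate of the latter with a corner at $z_j$. In a regular $n$-gon with $n\ge4$, the open disk of radius $\ell$ around a vertex meets only the two adjacent sides. This proves the first claim.

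Non-adjacent vertices are joined by $p$ consecutive sides, with $2\le p\le n/2$. These make acute angles with their mean direction. Projecting on that direction shows that the distance is at least $\ell\sin(p\pi/n)/\sin(\pi/n)\ge\sqrt2\,\ell$.

Choose a partition $\sum_\nu\zeta_\nu^2=1$ with $\sum_\nu|\nabla\zeta_\nu|^2\le C\ell^{-2}$ as follows. For each vertex there is a member $\zeta_j$ supported within distance $\ell/3$ of $z_j$. The other members have supports of diameter less than $\ell/10$, at distance at least $\ell/6$ from all vertices. Each of these meets at most one side, so $q_\Omega(\zeta_\nu\phi)\ge\Theta_0\|\zeta_\nu\phi\|^2$ for them. If $\phi$ is orthogonal to the $nd$ functions $\zeta_j\psi_{j,a}$, then $q_\Omega(\zeta_j\phi)\ge(\mu+g_0)\|\zeta_j\phi\|^2$. The IMS formula now gives $q_\Omega(\phi)\ge(\mu+g_0-C\ell^{-2})\|\phi\|^2$, and the min-max principle concludes the proof.
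\end{proof}

\subsection{Analytic dependence on the aspect ratio}

\begin{proof} (Lemma~\ref{anal})
Put $\sigma=\epsilon/L$ and $(V_\sigma\psi)(x)=\psi(e^{-\sigma}x_1,e^\sigma x_2)$. This unitary map takes functions on the rectangle to functions on the square of side $L$. It transforms the energy into
\begin{equation}\label{qs}
e^{2\sigma}\|(\partial_1-iA_1)\psi\|^2+e^{-2\sigma}\|(\partial_2-iA_2)\psi\|^2 .
\end{equation}
For complex $\sigma$ this differs from the form at $\sigma=0$ by a relative amount $O(|\sigma|)$. For large $L$, the circle $|z-\mu|=g_0/4$ stays a fixed distance from the spectrum of the square. By the resolvent series, the Riesz projection $P_\sigma$ for this circle and the operator $(H_\sigma-\mu)P_\sigma$ are analytic and bounded for $|\sigma|\le\sigma_0$. Here $H_\sigma$ is the operator of \eqref{qs}, and $\sigma_0$ and the bounds do not depend on $L$. For real $|\epsilon|\le4X$ and large $L$ we have $P_\sigma=V_\sigma PV_\sigma^{-1}$.

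The same construction on the quadrant $S$ gives an analytic projection $p_\sigma$, equal to $V_\sigma p_0V_\sigma^{-1}$ for small real $\sigma$. By Lemma~\ref{decay}, $u_a$ lies in the domain of the generator $\mathcal D=x_2\partial_2-x_1\partial_1$ of $V_\sigma$. Differentiating $u_a^\sigma=p_\sigma u_a^\sigma$, where $u_a^\sigma=V_\sigma u_a$, gives
\[
\frac{\mathrm d}{\mathrm d\sigma}u_a^\sigma=\frac{\mathrm dp_\sigma}{\mathrm d\sigma}\,u_a^\sigma+\sum_b\langle u_b,\mathcal Du_a\rangle\,u_b^\sigma .
\]
This linear system has analytic coefficients, so $u_a^\sigma$ is analytic near $\sigma=0$ with values in $L^2(S)$.

The function $\psi^\sigma_{j,a}=V_\sigma\psi_{j,a}$ is obtained from $u_a^{\pm\sigma}$ by a rotation, a magnetic translation and a restriction, none of which depends on $\sigma$. Hence the entries
\[
\langle\psi^{\bar\sigma}_{j',a'},P_\sigma\psi^\sigma_{j,a}\rangle,\qquad\langle\psi^{\bar\sigma}_{j',a'},(H_\sigma-\mu)P_\sigma\psi^\sigma_{j,a}\rangle
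\]
of $G$ and $W$ are analytic and bounded on a disk in $\sigma$, uniformly in $L$. At $\sigma=0$ we have $G\to1$ as $L\to\infty$. By Cauchy's estimate $\|G-1\|\le1/2$ for $|\sigma|\le4X/L$ and large $L$. So $G^{-1/2}WG^{-1/2}$ is analytic and bounded there.
\end{proof}

\end{document}
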